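\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Str}{\operatorname{Str}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\FP}{\operatorname*{FP}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathscr L}
\newcommand{\cH}{\mathscr H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fA}{\mathfrak A}
\newcommand{\oM}{\overline M}

\begin{document}

\title[Analytic Torsion on Asymptotically Hyperbolic Manifolds]
{A Cheeger-M\"uller Theorem on Asymptotically Hyperbolic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

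\begin{abstract}
We define the renormalized analytic torsion of an odd-dimensional
asymptotically hyperbolic manifold with a unitary flat bundle and prove a
Cheeger-M\"uller theorem for it. We assume no acyclicity, no spectral gap and no
evenness of the metric. The analytic torsion differs from the Reidemeister
torsion of the compactification by Cheeger's half-torsion of the conformal
boundary, and by the integral over the boundary of a universal local density.
In dimension three we deduce a factorization formula, with explicit constant,
for the determinant of the twisted Laplacian on the boundary of an arbitrary
convex cocompact hyperbolic manifold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the Ray-Singer analytic torsion of an odd-dimensional
asymptotically hyperbolic manifold. By such a manifold we mean the interior $M$
of a compact oriented manifold $\oM$ with non-empty boundary $N$, together with a
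metric which on a collar of $N$ has the form
\begin{equation}\label{metric}
g=\frac{dx^2+h_x}{x^2}.
\end{equation}
Here $h_x$ is a family of metrics on $N$, smooth up to $x=0$. The basic examples
are the convex cocompact hyperbolic manifolds of infinite volume. We want to
define the analytic torsion of $(M,g)$ and to compare it with the Reidemeister
torsion of $\oM$.

On a closed manifold the two torsions agree, as conjectured by Ray and Singer
\cite{RS} and proved by Cheeger \cite{Che} and M\"uller \cite{Mue}. Compact
manifolds with boundary were treated by L\"uck \cite{Lue} and by Br\"uning and Ma
\cite{BM1,BM2}. There are now versions for cylindrical ends \cite{Has}, cusps
\cite{ARS1,Ver}, isolated conical singularities \cite{Lud,HS} and wedges
\cite{ARS2}.

On asymptotically hyperbolic manifolds, renormalized traces have been used to
study the index \cite{Alb}, the eta invariant \cite{GMP}, and determinants in even
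dimensions \cite{Gui}. A regularized torsion for convex cocompact hyperbolic
manifolds is the subject of a recent preprint of Lee \cite{Lee}. We have not had
access to its text and do not use it; it may overlap with the hyperbolic case of
Theorem \ref{main1} and with \eqref{selberg}. To our knowledge no comparison with
Reidemeister torsion was known in this setting. Zograf's formula for Schottky
groups (see \cite{MT}) and one-loop computations in physics \cite{GMY} suggest
that a determinant on $N$ should enter. We show that it does, in every odd
dimension and for every metric \eqref{metric}.

Our strategy comes from the work of M\"uller and Vertman \cite{MV} on cones. They
remove the higher order terms of the metric by a variational formula and split
the de Rham complex of the exact cone into short subcomplexes. Summing over these
gives a torsion-like invariant of the cross-section and a residual term, which
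they identify as a local boundary term by comparison with the truncated cone. We
carry out these steps at infinity, where two new difficulties appear. The
spectrum in the middle degrees reaches zero, with a threshold of infinite
multiplicity. Also, the volume grows exponentially, so the higher order terms of
$h_x$ are not trace class perturbations. We deal with both by continuing
renormalized traces of the first order resolvent through the threshold, adapting
a commutator argument of Higson \cite{Hig}.

The results are stated in Section \ref{statement}. Section \ref{variation}
contains the variational formula. In Section \ref{threshold} we prove that the
torsion exists and reduce to the case where $h_x$ is constant. The torsion of the
model end is computed in Section \ref{model}. In Section \ref{truncated} we
compare with truncated manifolds and prove the main theorem. Section
\ref{three} treats hyperbolic three-manifolds.

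\section{Preliminaries and statement of main results}\label{statement}

\subsection{Definition of the Renormalized Analytic Torsion}

Throughout, $\dim M=m=n+1$ with $n\ge2$ even, and $h=h_0$. The function $x$ is
part of the data. Choosing it amounts to choosing $h$ in its conformal class. We
extend it to a positive smooth function on $M$.

Let $E$ be the flat Hermitian bundle over $\oM$ associated with a unitary
representation. Let $D=d+d^*$ and $\Delta=D^2$ act on $E$-valued forms, and let
$\cN$ be multiplication by the degree. We write $\cH^k$ for the space of
$L^2$-harmonic $k$-forms and $P$ for the projection onto $\bigoplus\cH^k$. For a
degree preserving endomorphism $a$, smooth up to $N$, put
\[
\theta_a(t):=\FP_{s=0}\Str\bigl(x^sa\,e^{-t\Delta}\bigr),
\]
where $\FP$ is the constant term of the Laurent expansion. By Lemma \ref{heat}
below, the following is defined for $z\gg0$:
\begin{equation}\label{Tz}
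\log T(M,z):=\frac12\frac{d}{ds}\Big|_{s=0}\frac1{\Gamma(s)}
\int_0^\infty t^{s-1}e^{-tz^2}\theta_{\cN}(t)\,dt .
\end{equation}
It is the renormalized value of
$\frac12\sum_k(-1)^{k+1}k\log\det(\Delta_k+z^2)$.

\begin{thm}\label{main1}
The function $\log T(M,z)$ continues analytically to $z>0$. There is a number
$T(M,E;g)>0$ such that, as $z\to0$,
\[
\log T(M,z)=\sum_k(-1)^{k+1}k\dim\cH^k\cdot\log z+\log T(M,E;g)+o(1).
\]
\end{thm}

We call $T(M,E;g)$ the analytic torsion. For closed manifolds this procedure
gives the usual definition.

\subsection{The Comparison with Reidemeister Torsion}

We omit $E$ from the notation for cohomology. The natural maps
\begin{equation}\label{hodge}
H^k(\oM,N)\to\cH^k\quad(k\le n/2),\qquad \cH^k\to H^k(\oM)\quad(k>n/2)
\end{equation}
are isomorphisms \cite{Maz,Yeg}. They define a norm $|\cdot|$ on
\[
\det H^*(\oM):=\bigotimes_k\bigl(\det H^k(\oM)\bigr)^{(-1)^{k+1}}
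\]
as follows. For $k>n/2$ use the norm of $\cH^k$. For $k\le n/2$ give the kernel
of $H^k(\oM)\to H^k(N)$ the quotient norm from $\cH^k$, and give its image $L_k$
the $L^2$-norm of $(N,h)$. Multiply the resulting norm on $\det H^*(\oM)$ by
$\prod_{k<n/2}|\det\partial_k|^{(-1)^k}$. Here
$\partial_k:H^k(N)/L_k\to\cH^{k+1}$ is the connecting homomorphism, regarded as a
map onto its image. This is the norm induced by the exact sequence of $(\oM,N)$,
cut off at $L_{n/2}$. With $\|\cdot\|^R$ the Reidemeister metric, put
\[
\|\cdot\|^{RS}:=T(M,E;g)\,|\cdot|,\qquad \tau(M,E;g):=\|\cdot\|^R/|\cdot|.
\]

Let $E_k$ be the nonzero spectrum, with multiplicities, of the Laplacian
$\Delta_{k,ccl}$ on coclosed $E$-valued $k$-forms on $(N,h)$. Cheeger's
half-torsion (see \cite{Bra}) is, in our normalization,
\begin{equation}\label{half}
\log T_{1/2}(N,E;h):=\frac12\sum_{k<n/2}(-1)^k\log\det\Delta_{k,ccl}
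=-\frac12\sum_{k\ge n/2}(-1)^k\log\det\Delta_{k,ccl}.
\end{equation}
The two expressions agree because $E_k=E_{n-1-k}$.

Write $h_x\sim\sum x^ih^{(i)}$ and let $R^N$ be the curvature of $h$. Give
$\nabla^jR^N$ the weight $j+2$ and $\nabla^jh^{(i)}$, $i\ge1$, the weight $i+j$. A
\emph{local invariant} is a linear combination of complete contractions of
products of these tensors.

\begin{thm}\label{main2}
For each even $n\ge2$ there is a local invariant $\mathcal P_n$ of weight $n$ such
that, for all $(M,g)$ of dimension $n+1$ and all $E$,
\[
\log\frac{\|\cdot\|^{RS}}{\|\cdot\|^{R}}
=-\log T_{1/2}(N,E;h)+\rk(E)\int_N\mathcal P_n\,d\mathrm{vol}_h .
\]
\end{thm}

We compute $\int\mathcal P_n$ only for hyperbolic three-manifolds. The following
immediate consequence does not involve it.

\begin{cor}
The number $T(M,E;g)\,T_{1/2}(N,E;h)/\tau(M,E;g)$ is the same for all unitary flat
bundles $E$ of a given rank.
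\end{cor}

\subsection{Hyperbolic Three-Manifolds}

Let $M=\Gamma\backslash\mathbb H^3$ be convex cocompact, with renormalized volume
$\Vol_R=\FP_{s=0}\int_Mx^s\,d\mathrm{vol}_g$. Let $[\gamma]$ run over the primitive
conjugacy classes of $\Gamma$, with multipliers $q=q_\gamma$, $|q|<1$, and
holonomies $E(\gamma)$. The Selberg zeta functions are
\begin{align*}
Z_0(s)&=\prod_{[\gamma]}\prod_{i,j\ge0}\det\bigl(1-E(\gamma)q^i\bar q^j|q|^s\bigr),\\
Z_1(s)&=\prod_\pm\prod_{[\gamma]}\prod_{i,j\ge0}
\det\bigl(1-E(\gamma)(q/|q|)^{\pm1}q^i\bar q^j|q|^s\bigr).
\end{align*}

\begin{thm}\label{main3}
Let $b=\dim H^1(\oM,N)$. Then $Z_1^*(1):=\lim_{z\downarrow0}z^{-2b}Z_1(1+z)$ exists
and is positive, and the Laplacian on sections of $E$ over $(N,h)$ satisfies
\[
\det\Delta_{N,E}=C^{\rk(E)\chi(N)}\,\tau(M,E;g)^2\,
e^{\rk(E)\Vol_R/3\pi}\,\frac{Z_1^*(1)}{Z_0(2)^2}.
\]
Here $C=2^{-2/3}\pi^{-1/2}e^{1/4-2\zeta'(-1)}$, with $\zeta$ the Riemann zeta
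function.
\end{thm}

\section{Variation of Analytic Torsion}\label{variation}

\subsection{Local Terms}

Let $\cL$ be the finite-dimensional space of functionals
$\rk(E)\int_N\mathcal P\,d\mathrm{vol}_h$, where $\mathcal P$ has weight at most $n$.
For two functions of the data $(M,g,x,E)$ we write $A\equiv B$ if $A-B\in\cL$.

\begin{remark}\label{closure}
There are finitely many data $\mathfrak d_i$ and elements $\ell_i\in\cL$ such that
a function $F$ lies in $\cL$ if and only if $F=\sum F(\mathfrak d_i)\ell_i$. Hence
membership in $\cL$ is preserved under integration and analytic continuation in a
parameter, and under passage to the coefficients of an asymptotic expansion. Each
instance of the identity involves finitely many data, so no uniformity in the
data is needed.
\end{remark}

The following description of the heat kernel is standard; see \cite{Alb}.

\begin{lemma}\label{heat}
The pointwise supertrace of $ae^{-t\Delta}$ equals $t^{-m/2}u(t,p)$, where $u$ is
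smooth on $[0,\infty)\times\oM$ and each of its derivatives is $O(e^{Ct})$ for some
$C$. For fixed $t$, the $i$-th Taylor coefficient of $u$ at $x=0$ is a universal
polynomial of weight $i$ in the jets of $h_x$ and $a$. The last statement also
holds for products of heat operators with $a$, $d$, $d^*$ and with commutators of
these operators with $\log x$.
\end{lemma}

\begin{proof}
Take normal coordinates $y$ at $y_0\in N$ and substitute $x=\varepsilon x'$,
$y=\varepsilon y'$. The metric becomes
$(dx'^2+h_{\varepsilon x'}(\varepsilon y'))/x'^2$. It is smooth in
$(\varepsilon,y_0)$ up to $\varepsilon=0$, where it is hyperbolic. Its
$\varepsilon$-derivatives grow at most exponentially with the distance from
$(1,0)$. The complement of the chart is at distance at least
$|\log\varepsilon|-C$, so by finite propagation speed it affects the kernel at
$(1,0)$ by $O(\varepsilon^je^{C_jt})$ for every $j$. Duhamel's formula and the
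Gaussian bounds for bounded geometry now give smoothness and the estimates. They
also express the Taylor coefficients as integrals of hyperbolic heat kernels
against Taylor coefficients of the metric and of $a$.
\end{proof}

Thus $\Str(x^sae^{-t\Delta})$ is meromorphic in $s$ with simple poles, and
$\theta_a(t)$ has an expansion in the powers $t^{j-m/2}$ as $t\to0$. For $z\gg0$ put
\[
\vartheta_a(z):=z\int_0^\infty e^{-tz^2}\theta_a(t)\,dt ,
\]
taking the finite part at $t=0$. Then $\partial_z\log T(M,z)=-\vartheta_{\cN}(z)$.

\subsection{The Variational Formula}

After reparametrizing the inner part of the collar, we may choose a metric $g_0$
on $M$ which equals $(dx^2+h)/x^2$ on $(0,1]\times N$. We call such a metric
\emph{exact}. We arrange that $|d\log x|_{g_0}\le1$ on $M$. Let $\chi$ be a cutoff
function, equal to $1$ near $0$ and supported in $[0,1)$. For small $x_0>0$ put
\begin{equation}\label{family}
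g_\mu:=g_0+\mu\,\chi(x/x_0)\,\frac{h_x-h}{x^2},\qquad 0\le\mu\le1 .
\end{equation}
Then $g_1$ and $g$ differ only on a compact set.

More generally, consider a family of inner products $\langle G_\mu\cdot,\cdot\rangle$
on a fixed complex, with torsions $T_\mu(z)$, and put $v=G_\mu^{-1}\dot G_\mu$. The
norm of a harmonic form is the least norm in its reduced cohomology class. So for
a generator $\sigma$ of the determinant line,
\begin{equation}\label{normvar}
\partial_\mu\log|\sigma|_\mu=-\tfrac12\Str(vP_\mu).
\end{equation}

\begin{prop}\label{var}
\textup{(a)} Suppose that $v$ has compact support and that the expansion of
$\theta_v(t)$ at $t=0$ contains only the powers $t^{j-m/2}$. Then
$\log T_1(z)-\log T_0(z)$ is analytic for $z>0$ and tends to
$\log|\sigma|_0-\log|\sigma|_1$ as $z\to0$. This applies to any change of the metric
on a compact set.

\textup{(b)} For the family \eqref{family} and $z\gg0$,
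\[
\log T_1(z)-\log T_0(z)\equiv\frac12\int_0^1z\,\vartheta_v(z)\,d\mu .
\]
\end{prop}

\begin{proof}
We have $\dot\Delta=d[d^*,v]+[d^*,v]d$. As in \cite{RS}, Duhamel's formula and
cyclicity of the trace give
\begin{equation}\label{RSid}
\partial_\mu\theta_{\cN}(t)=t\,\partial_t\theta_v(t).
\end{equation}
Since $\theta_v$ has no constant term, integration by parts in \eqref{Tz} turns
this into $\partial_\mu\log T_\mu(z)=\frac12z\vartheta_v(z)$.

In case (a) all traces in this computation are ordinary traces. If $\phi$ is a
cutoff function near the support of $v$, then $\phi e^{-\Delta/2}$ is
Hilbert-Schmidt, uniformly in $\mu$. So $\theta_v(t)$ is uniformly bounded for
$t\ge1$ and tends to $\Str(vP_\mu)$ as $t\to\infty$. Hence
$z\vartheta_v(z)\to\Str(vP_\mu)$ boundedly, and \eqref{normvar} gives the claim.

In case (b) cyclicity fails. From
$\Tr(x^s[A,B])=\Tr(x^s(A-x^{-s}Ax^s)B)$ we obtain the trace defect formula (compare
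\cite{MN})
\[
\FP_{s=0}\Tr\bigl(x^s[A,B]\bigr)
=\operatorname*{Res}_{s=0}\Tr\bigl(x^s[\log x,A]B\bigr).
\]
By Lemma \ref{heat}, each such residue is the integral over $N$ of a universal
polynomial of weight $n$ in the jets of $h+\mu(h_x-h)$ and $h_x-h$. So for each
$t$, the identity \eqref{RSid}, integrated over $\mu$, holds modulo $\cL$. Now apply
Remark \ref{closure}.
\end{proof}

\section{Analytic Torsion under Higher Order Deformations}\label{threshold}

\subsection{Decomposition of the de Rham Complex}

Put $r=-\log x$ and
\[
\alpha_j:=\frac n2-j,\qquad \nu_j:=\sqrt{\alpha_j^2+z^2}.
\]
On the collar write a form as $\sum_jx^{\alpha_j}(\phi_j+dr\wedge\psi_j)$, where
$\phi_j(r)$ and $\psi_j(r)$ are $j$-forms on $N$. For the exact metric this is an
isometry onto $L^2(dr;L^2\Omega^*(N,E)\otimes\mathbb C^2)$, and
\[
D_0=c\,\partial_r+Z+x\begin{pmatrix}D_N&0\\0&-D_N\end{pmatrix},\qquad
c=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
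\]
Here $Z=-\alpha_j\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ on the
pair $(\phi_j,\psi_j)$. Let $\Pi_0$ be the projection onto the pair with $j=n/2$,
where $Z=0$, and put $\Pi_1=1-\Pi_0$.

As in \cite{MV}, the complex on the collar is an orthogonal sum of subcomplexes of
two types. A harmonic $j$-form on $N$ gives a \emph{channel}, a complex in degrees
$j,j+1$ with differential $\partial_r-\alpha_j$. A coclosed eigenform $e$ with
eigenvalue $\eta\in E_k$ gives a \emph{mode}, a complex in degrees $k,k+1,k+2$
spanned by $e$, $d_Ne$, $dr\wedge e$ and $dr\wedge d_Ne$. On a mode,
\[
D_0=c\,\partial_r+Z+\sqrt\eta\,x\,\Gamma_0 ,
\]
where the constant symmetric matrix $\Gamma_0$ anticommutes with $c$ and
$\Gamma_0^2=1$. The Laplacians in degrees $k$ and $k+2$ are
\begin{equation}\label{scalar}
-\partial_r^2+\alpha_k^2+\eta x^2,\qquad-\partial_r^2+\alpha_{k+1}^2+\eta x^2 .
\end{equation}

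\begin{lemma}\label{nokernel}
A mode has no $L^2$-harmonic forms, either on $0<x<\infty$ or on $0<x\le1$ with
absolute boundary conditions.
\end{lemma}

\begin{proof}
In degrees $k$ and $k+2$ this is clear, since $\eta>0$. A closed $L^2$-form of degree
$k+1$ is $d(ue)$, where $u\in L^2(e^{2\alpha_{k+1}r}dr)$ and
$u'\in L^2(e^{2\alpha_kr}dr)$. If $\alpha_k\ge1$, then $u\to0$ as $r\to\infty$. So for
all $\alpha_k\neq0$ Hardy's inequality gives $u\in L^2(e^{2\alpha_kr}dr)$, and the
form is exact. If $\alpha_k=0$, then $u=o(\sqrt r)$. Cutting $u$ off linearly on
$[j,2j]$ shows that the form is a limit of exact forms.
\end{proof}

\subsection{The Resolvent at the Threshold}

We identify the $L^2$-spaces of $g_\mu$ and $g_0$ by $G_\mu^{1/2}$. Then
$D_\mu=D_0+V_\mu$, where $V_\mu$ is supported in $x\le x_0$ and has the form
$xA_0(x)+x^2A_1(x)$. Here $A_i(x)$ is a smooth family of differential operators of
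order $i$ on $N$.

Let $H^p$ be the Sobolev spaces of $g_0$. For $\delta\in\{\frac18,\frac38\}$ put
\[
\cX^p:=x^\delta H^p,\qquad
\cY^p:=\{u\in x^{-\delta}H^p:\ \Pi_1u\in\cX^p,\ x\nabla^Nu\in\cX^{p-1}\},
\]
where the last two conditions refer to the collar.

\begin{prop}\label{resolvent}
For small $x_0$ there is a neighborhood $U\subset\mathbb C$ of $[0,\infty)$ with the
following properties. The resolvent $R_\mu(z)=(D_\mu+iz)^{-1}$ continues
holomorphically to $U\setminus\{0\}$ as a map $\cX^p\to\cY^{p+1}$, continuously in
$\mu$. At $z=0$ it has at most a simple pole, with residue $-iP_\mu$, and
$\cH^*\subset\cX^0$. The derivative $\partial_z^qR_\mu$ maps $\cX^p$ to
$\cY^{p+q+1}$.
\end{prop}

\begin{proof}
\emph{Step 1: gluing.} Let $B$ be one of the self-adjoint operators considered in
Steps 2 and 3. Suppose that it has a model near $r=\infty$ whose resolvent $R'(z)$
continues to a neighborhood of $[0,\infty)$. Put
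\[
S(z)=\chi_1R'(z)\chi_2+\chi_3(B+iz_0)^{-1}\chi_4 .
\]
Here $\chi_2+\chi_4=1$, $\chi_1\chi_2=\chi_2$ and $\chi_3\chi_4=\chi_4$. The functions
$\chi_1,\chi_2$ are supported in $r>0$, and $\chi_3,\chi_4$ vanish near $r=\infty$. In
both cases $(B+iz)S(z)-1$ will be compact on $\cX^0$, and small at $z=z_0$ if $z_0$
is large. The analytic Fredholm theorem then continues $(B+iz)^{-1}$
meromorphically, with polar parts of finite rank. By the spectral theorem there is
no pole for $z>0$, and $iz(B+iz)^{-1}$ converges strongly to the projection onto
$\ker B$ as $z\downarrow0$. So the pole at $0$ is at most simple, and its residue is
$-i$ times this projection.

\emph{Step 2: modes.} The kernel of $(c\partial_r+Z+iz)^{-1}$ is bounded by
$C|e^{-\nu_j|r-r'|}|$ on the $j$-th pair, where $\nu_{n/2}=z$. It is holomorphic in
$z$ near $[0,\infty)$. Since $|\alpha_j|\ge1$ for $j\ne n/2$, this operator maps
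$x^\delta L^2$ to $x^{-\delta}H^1$ on $r>0$, and its $\Pi_1$-part maps to
$x^\delta H^1$.

Use it as the model for a mode with $\eta=1$ on the whole line. The error is
compact, because $2\delta<1$ and because
$\|xu\|+\|u'\|\le C(\|D_0u\|+\|u\|)$. By Lemma \ref{nokernel} there is no pole at
$0$. Hence $u=(D_0+iz)^{-1}f$ is holomorphic near $[0,\infty)$, and locally uniformly
in $z$,
\[
\|x^{1-\delta}u\|+\|x^{-\delta}\Pi_1u\|+\|\min(x^\delta,x^{-\delta})u\|
\le C\|x^{-\delta}f\| .
\]
A general mode arises from this one by the substitution $x\mapsto\sqrt\eta\,x$.
Therefore on $r>0$, uniformly in $\eta\in E_k$,
\[
\|x^{-\delta}\sqrt\eta\,xu\|+\|x^{-\delta}\Pi_1u\|+\|x^\delta u\|\le C\|x^{-\delta}f\| .
\]
Taking the sum over all modes and channels, and using the equation to bound $u'$,
we obtain a holomorphic model $R'(z):\cX^0\to\cY^1$ on the collar.

\emph{Step 3: the exact metric.} Apply Step 1 to $D_0$ on $M$. The error has compact
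support and gains a derivative, so it is compact. This continues
$R_0(z):\cX^0\to\cY^1$. In particular $P_0$ has finite rank, with range in $\cY^1$.
For $u$ in this range the equation gives $\partial_r\Pi_0u\in x^\delta L^2$. Since
$u\in L^2$, Hardy's inequality yields $u\in\cX^0$. Thus $P_0:\cY^1\to\cX^0$ is bounded.

\emph{Step 4: the family.} For $z\ge1$ nothing needs proof, because conjugation by
$x^\delta$ changes $D_\mu$ by an operator of norm at most $\delta$. Near $[0,1]$ the
operator
\[
(D_0+P_0+iz)^{-1}=R_0(z)(1-P_0)+(1+iz)^{-1}P_0
\]
is holomorphic. The norm of $V_\mu:\cY^1\to\cX^0$ is $O(x_0^{1-2\delta})$. So for
small $x_0$ a Neumann series continues $R^\sharp=(D_\mu+P_0+iz)^{-1}$ holomorphically
to a fixed neighborhood of $[0,1]$, and
\[
R_\mu=R^\sharp+R^\sharp P_0\,(1-P_0R^\sharp P_0)^{-1}P_0R^\sharp .
\]
On the range of $P_0$, the matrix $1-P_0R^\sharp P_0$ is close to $iz/(1+iz)$. By
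Rouch\'e's theorem its determinant has exactly $\rk P_0$ zeros near $[0,1]$. As in
Step 1, $R_\mu$ has a simple pole at $0$ with residue $-iP_\mu$. Reduced cohomology
is a quasi-isometry invariant, so $\rk P_\mu=\rk P_0$. Hence all these zeros lie at
$z=0$. The argument of Step 3 shows that the range of $P_\mu$ lies in $\cX^0$.

\emph{Step 5: regularity.} The commutators of $D_\mu$ with $x\nabla^N$ and with
$\Pi_1$ map $\cY^{p+1}$ to $\cX^p$. Apply elliptic regularity in turn to $u$,
$x\nabla^Nu$ and $\Pi_1u$. It shows that $u\in\cY^1$ and $(D_\mu+iz)u\in\cY^p$ imply
$u\in\cY^{p+1}$. Since $(D_\mu+iz)\partial_z^qR_\mu=-iq\,\partial_z^{q-1}R_\mu$, the
remaining claims follow by induction.
\end{proof}

\subsection{Continuation of Renormalized Traces}

We drop the index $\mu$. For $w\ge0$ let $\fA_w$ consist of the differential
operators on $M$ which, for small $x$, are finite sums of terms $x^iA(x)$. Here
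$i\ge1$, and $A(x)$ is a family of differential operators on $N$ of order at most
$i-w$, smooth up to $x=0$. Compactly supported operators belong to every $\fA_w$.
A \emph{word of weight $w$} is a product
\[
W=x^sa_0R\,a_1R\cdots a_lR,\qquad a_i\in\fA_{w_i},\quad\sum w_i=w .
\]
We also allow $a_0$ to be, for small $x$, a constant parallel endomorphism with
$a_0=\Pi_1a_0\Pi_1$. It then has weight zero. Each factor $a_i$ maps
$\cY^{p+\operatorname{ord}a_i}$ to $\cX^p$.

\begin{lemma}\label{words}
Let $W$ be a word and let $q$ be large. Then $\Tr\partial_z^qW$, defined for
$\operatorname{Re}s\gg0$ and $z\gg0$, continues to $\operatorname{Re}s>-\frac18$,
$z\in U\setminus\{0\}$. The continuation is holomorphic apart from poles at integer
values of $s$, and it is continuous in $\mu$.
\end{lemma}

\begin{proof}
Let $(y_i)$ be an isometric embedding of $(N,h)$ in a Euclidean space, and put
$X_i=\nabla^N_{\operatorname{grad}y_i}$ and $\xi=x\partial_x$. Cut these off so that
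they are defined on $M$. For small $x$ we have $\sum_i[X_i,y_i]=n$. For $a\in\fA_w$,
\[
[a,y_i]\in\fA_{w+1},\qquad[a,X_i]\in\fA_w,\qquad
[D,y_i]\in\fA_1,\qquad[D,X_i]\in\fA_0 .
\]
We also use $[R,A]=-R[D,A]R$. All identities below are first obtained for $z\gg0$,
and they persist by analytic continuation.

Suppose first that $w\ge n+2$. If a word has weight $w'\ge1$, its product with $X_i$
on the left is a sum of words of weight $w'-1$. To see this, move $X_i$ to the right
until it meets a factor of positive weight, which absorbs it. Hence
$X_{i_1}\cdots X_{i_j}W$ is a sum of words of positive weight for $j\le n+1$.

Such a word has a factor in $\fA_1$, and this factor gains a power of $x$. Use
Proposition \ref{resolvent} with $\delta=\frac18$ to the right of this factor and with
$\delta=\frac38$ to the left of it. For $p$ and $q$ large and
$\operatorname{Re}s>-\frac18$, we find that $\partial_z^qW$ maps $x^{1/8}H^p$ into
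\[
\{u:\ (\nabla^N)^ju\in x^{1/4}H^{p+m+1}\ \text{ for all }j\le n+1\}.
\]
The inclusion of this space into $x^{1/8}H^p$ is of trace class. Indeed, on the
collar it factors through
$e^{-r/8}(1-\partial_r^2)^{-1}\otimes(1+\Delta_N)^{-(n+1)/2}$. So the trace is
holomorphic in this case.

For general $w$ define, following the idea of \cite{Hig},
\[
H(A):=\sum_i[A,y_i]X_i-[\xi,A].
\]
Euler's identity for principal symbols gives $H(a)+wa\in\fA_{w+1}$ for $a\in\fA_w$.
It also gives $H(D)\in\fA_1$, since $c\partial_r+Z$ commutes with $y_i$ and $\xi$ for
small $x$. The product rule
\[
H(AB)=H(A)B+AH(B)+\sum_i[A,y_i][B,X_i]
\]
implies
\[
H(R)=-R\,H(D)R+\sum_iR[D,y_i]R[D,X_i]R .
\]
Consequently $H(W)+(s+w)W$ is a sum of words of weight $w+1$, with coefficients
polynomial in $s$.

On the other hand, for $\operatorname{Re}s\gg0$ cyclicity gives
\[
\Tr\partial_z^qH(W)=-\Tr\Bigl(\sum_i[X_i,y_i]\,\partial_z^qW\Bigr).
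\]
This equals $-n\Tr\partial_z^qW$ plus the trace of a word of arbitrarily high weight.
Therefore $(s+w-n)\Tr\partial_z^qW$ is a combination of such traces for words of
weight $w+1$. Finitely many steps reduce the claim to the first case.
\end{proof}

\begin{prop}\label{continuation}
For the family \eqref{family} and $a\in\{v,\cN\}$, the function
$\vartheta_a(z)-z^{-1}\Str(aP)$ continues holomorphically to a neighborhood of
$[0,\infty)$, continuously in $\mu$.
\end{prop}

\begin{proof}
The degree preserving part of $R$ is $-iz(\Delta+z^2)^{-1}$. So for $q$ and $z$ large,
\begin{equation}\label{qth}
\partial_z^q\vartheta_a(z)=i\FP_{s=0}\Tr\bigl(x^s(-1)^{\cN}a\,\partial_z^qR(z)\bigr).
\end{equation}
Since $v\in\fA_1$, Lemma \ref{words} applies directly to $a=v$.

The Hodge star shows that $\theta_1=0$ and $\Str P=0$. So we may replace $\cN$ by
$\cN-m/2$. On the range of $\Pi_0$, the endomorphism $(-1)^{\cN}(\cN-m/2)$ is the
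scalar $\frac12(-1)^{n/2+1}$. Its remaining part is an admissible factor $a_0$. It is
therefore enough to treat $\chi\Pi_0$. Since $c^2=-1$ and $Z\Pi_0=0$,
\[
[D,\,x^s\chi\,c\,\Pi_0]=s\,x^s\chi\,\Pi_0+x^sa',\qquad a'\in\fA_0 .
\]
The left side has zero trace against $\partial_z^qR$. Hence
\[
\Tr(x^s\chi\Pi_0\,\partial_z^qR)=-s^{-1}\Tr(x^sa'\,\partial_z^qR),
\]
and Lemma \ref{words} applies again.

Thus \eqref{qth} continues to $U\setminus\{0\}$. For $\operatorname{Re}s\gg0$,
Proposition \ref{resolvent} shows that the principal part at $z=0$ of the trace in
\eqref{qth} is $\partial_z^q(iz)^{-1}\Str(x^saP)$. This persists for all $s$ by
continuation. The function $\Str(x^saP)$ is holomorphic at $s=0$, because
$\cH^*\subset\cX^0$. Integrating $q$ times in $z$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
For the metrics $g_\mu$ the theorem follows from Proposition \ref{continuation} and
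$\partial_z\log T=-\vartheta_{\cN}$. Proposition \ref{var}(a) carries it over from
$g_1$ to $g$.
\end{proof}

\begin{cor}\label{reduction}
We have $\log\|\sigma\|^{RS}_g\equiv\log\|\sigma\|^{RS}_{g_0}$.
\end{cor}

\begin{proof}
By Proposition \ref{var}(a), $g$ and $g_1$ have the same Ray-Singer metric. By
Proposition \ref{continuation} and Remark \ref{closure}, the congruence of Proposition
\ref{var}(b) holds for all $z>0$, and we may take constant terms at $z=0$. The right
side tends to $\frac12\int_0^1\Str(vP_\mu)\,d\mu$. This equals
$\log|\sigma|_0-\log|\sigma|_1$ by \eqref{normvar}.
\end{proof}

\section{Analytic Torsion of the Model End}\label{model}

Let $Y=(0,1]\times N$, with the metric $(dx^2+h)/x^2$ and absolute boundary conditions
at $x=1$. Define $T(Y,z)$ by \eqref{Tz}. Put $b_j=\dim H^j(N)$, let $\zeta_k$ be the
zeta function of $E_k$, and write
\[
\Theta_k(u):=\sum_{\eta\in E_k}e^{-u\eta}
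=\sum_{i=1}^{n/2}c_{k,i}u^{-i}+\zeta_k(0)+O(u),\qquad u\to0 .
\]
The heat expansion on $N$ and the Hodge decomposition give
\begin{equation}\label{loc}
c_{k,i}\in\cL,\qquad\zeta_j(0)+\zeta_{j-1}(0)+b_j\in\cL .
\end{equation}
Below, $\kappa$ denotes a constant which may depend on the data and change from line
to line.

\begin{prop}\label{modelprop}
There is an analytic function $J$ on $z>0$ such that $\log T(Y,z)\equiv J(z)$ for
$z\gg0$, and $J(z)=\kappa\log z+J_0+o(1)$ as $z\to0$, where
\[
J_0\equiv-\log T_{1/2}(N,E;h)-\frac12\sum_{j>n/2}(-1)^jb_j\log(2j-n).
\]
\end{prop}

The proof is a double summation, as in \cite{MV}; see also \cite{LV}.

\begin{proof}
\emph{Step 1: the sum over modes.} Let $\theta_j(t)$ and $\theta_k(t,\eta)$ be the
function $\theta_{\cN}$ of a single channel and of a single mode. By scaling, the
contribution of a mode to $\Str(x^s\cN e^{-t\Delta})$ is
\[
\eta^{-s/2}\Phi(s,t)+\rho(s,t,\eta).
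\]
Here $\Phi=\Phi_{-1}/s+\Phi_0+O(s)$ is the contribution of the mode with $\eta=1$ on
$0<x<\infty$. The difference $\rho$ is entire in $s$, by finite propagation speed. It
decreases rapidly in $\eta$, because $(\sqrt\eta\,x)^je^{-t\Delta}$ is bounded
uniformly in $\eta$ for every $j$. Hence
\[
\theta_k(t,\eta)=-\tfrac12\Phi_{-1}\log\eta+\Phi_0+\rho(0,t,\eta),
\]
and the sum over $E_k$ contributes
$\frac12\Phi_{-1}\zeta_k'(0)+\Phi_0\zeta_k(0)+\sum\rho(0,t,\eta)$. This is the value
at $s=0$ of $\sum\eta^{-s}\theta_k(t,\eta)$. We denote such regularized sums by
$\sum^\zeta$.

For $\eta=0$ a mode splits into two channels, so
$\theta_k(t,0)=\theta_k(t)+\theta_{k+1}(t)$. Therefore
\begin{equation}\label{modesum}
\theta_{\cN}(t)=\sum_j\bigl(\zeta_j(0)+\zeta_{j-1}(0)+b_j\bigr)\theta_j(t)
+\sum_k\ \sideset{}{^\zeta}\sum_{\eta\in E_k}\bigl(\theta_k(t,\eta)-\theta_k(t,0)\bigr).
\end{equation}
By \eqref{loc}, the first sum contributes an element of $\cL$ to $\log T(Y,z)$.

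\emph{Step 2: scalar operators.} On a mode, $\partial D_0/\partial\sqrt\eta=x\Gamma_0$
is odd and decays exponentially. So the McKean-Singer argument shows that the
unweighted supertrace does not depend on $\eta$. This eliminates the middle degree:
\[
\theta_k(t,\eta)-\theta_k(t,0)=(-1)^k(\varphi^D-\varphi^R),\qquad
\varphi^\bullet=\Tr\bigl(e^{-tA^\bullet_\eta}-e^{-tA^\bullet_0}\bigr).
\]
Here $A^R_\eta$ is the first operator in \eqref{scalar}, with the condition
$(x\partial_x+\alpha_k)\phi=0$ at $x=1$. The operator $A^D_\eta$ is the second one,
with the Dirichlet condition.

The relative determinants $F^\bullet=\exp(-\int_0^\infty e^{-tz^2}\varphi^\bullet\,dt/t)$
are quotients of Jost functions. With $\lambda=\sqrt\eta$,
\begin{align*}
F^R&=\Gamma(1+\nu_k)\Bigl(\frac\lambda2\Bigr)^{-\nu_k}
\frac{\lambda I'_{\nu_k}(\lambda)+\alpha_kI_{\nu_k}(\lambda)}{\nu_k+\alpha_k},\\
F^D&=\Gamma(1+\nu_{k+1})\Bigl(\frac\lambda2\Bigr)^{-\nu_{k+1}}I_{\nu_{k+1}}(\lambda).
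\end{align*}
Each of them is a product $\prod_i(1+\eta/\lambda_i^\bullet)$, where
$\lambda_i^\bullet(z)>0$ are the eigenvalues of a Bessel operator on $(0,1)$. Thus
\[
\log F^\bullet=\int_0^\infty(1-e^{-u\eta})\sum_ie^{-u\lambda_i^\bullet}\,\frac{du}u .
\]

\emph{Step 3: interchange of sum and integral.} Put
\[
K_k(u,z)=\sum_i\bigl(e^{-u\lambda_i^R}-e^{-u\lambda_i^D}\bigr),\qquad
\widetilde\Theta_k(u)=\Theta_k(u)-\mathbf 1_{u<1}\sum_{i\ge1}c_{k,i}u^{-i},
\]
and define
\[
J(z):=\frac12\sum_k(-1)^k\int_0^\infty
\bigl(\zeta_k(0)-\widetilde\Theta_k(u)\bigr)K_k(u,z)\,\frac{du}u .
\]
The Bessel operators form holomorphic sectorial families near $z>0$. So $K_k$ is
analytic in $z$ and $O(u^{-1/2}e^{-cu})$, locally uniformly, and $J$ is analytic.

Both $J(z)$ and the contribution of the second sum in \eqref{modesum} depend linearly
on the spectra $E_k$. Extend them to formal linear combinations of data. We claim
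that they agree on every combination for which all $c_{k,i}$ vanish. Their difference
is then a linear function of the $c_{k,i}$, and so it lies in $\cL$.

By the Feynman-Kac formula,
$\varphi^\bullet(t,\eta)=-\int(1-e^{-u\eta})\,\mathfrak m_t^\bullet(du)$ for positive
measures $\mathfrak m_t^\bullet$. Comparison with Step 2 gives
\[
\int_0^\infty e^{-tz^2}\mathfrak m^\bullet_t(du)\,\frac{dt}t
=\sum_ie^{-u\lambda_i^\bullet}\,\frac{du}u .
\]
If all $c_{k,i}$ vanish, then $\Theta_k$ and $\Theta_k'$ are bounded. By Step 1,
$\varphi^\bullet$ is a combination of $\log\eta$, a constant and a rapidly decreasing
function. On such functions $\sum^\zeta$ then agrees with the Abel sum
$\lim_{\varepsilon\to0}\sum e^{-\varepsilon\eta}$. Since
$|\Theta_k(u+\varepsilon)-\Theta_k(\varepsilon)|\le C(1-e^{-u})$, dominated convergence
gives
\[
\sideset{}{^\zeta}\sum_\eta\varphi^\bullet(t,\eta)
=-\int\bigl(\zeta_k(0)-\Theta_k(u)\bigr)\,\mathfrak m_t^\bullet(du).
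\]
The same bound shows that the integral against $e^{-tz^2}dt/t$ converges absolutely.
Fubini's theorem proves the claim.

\emph{Step 4: the limit $z\to0$.} We use
$\lambda I_\nu'\pm\nu I_\nu=\lambda I_{\nu\mp1}$. For $k<n/2$ it shows that the two
sequences $\lambda_i^R$ and $\lambda_i^D$ have the same positive limits. So this $k$
contributes $o(1)$.

For $k\ge n/2$ the same holds after removing the lowest eigenvalue $\lambda^R_1$. The
power series of $F^R$ gives
\[
\lambda_1^R\sim2|\alpha_{k+1}|(\nu_k+\alpha_k)\sim
\begin{cases}2|\alpha_{k+1}|\,z,&k=n/2,\\
|\alpha_{k+1}|\,z^2/|\alpha_k|,&k>n/2.\end{cases}
\]
The $k$-th integral in $J$ is therefore
\[
\int_0^\infty\bigl(\zeta_k(0)e^{-u}-\widetilde\Theta_k(u)\bigr)\frac{du}u
-\zeta_k(0)\log\lambda_1^R+o(1).
\]
The first term is $\log\det\Delta_{k,ccl}$, up to a universal linear combination of the
$c_{k,i}$. By \eqref{half} these determinants add up to $-\log T_{1/2}$. The constant
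terms of $-\frac12\sum_{k\ge n/2}(-1)^k\zeta_k(0)\log\lambda_1^R$ add up to
\[
\frac12\sum_{j>n/2}(-1)^j\bigl(\zeta_{j-1}(0)+\zeta_j(0)\bigr)\log2|\alpha_j| .
\]
Now use \eqref{loc} and $2|\alpha_j|=2j-n$.
\end{proof}

\section{Comparison with the Truncated Manifolds}\label{truncated}

In this section $M$ carries the exact metric $g_0$, and $W$ stands for $M$ or $Y$. The
norm $|\cdot|_Y$ on $\det H^*(Y)=\det H^*(N)$ is defined as in Section
\ref{statement}, with respect to the boundary $x=0$.

Fix $\rho=\frac18$. Let $W_\rho$ be the compact manifold obtained by removing
$\{x<\rho\}$, with absolute boundary conditions. Let $W'$ be the intermediate complex
in which the modes are cut off at $x=\rho$, with absolute conditions, while the
channels still extend to $x=0$. Let $\sigma_W$ generate $\det H^*(W)$. The torsions of
$M'$ and $Y'$ will occur only in combinations whose heat trace is $O(t^\infty)$ at
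$t=0$. No regularization in $t$ is needed for these.

\subsection{Truncation of the Modes}

\begin{prop}\label{modes}
The function
\[
\log T(M,z)-\log T(M',z)-\log T(Y,z)+\log T(Y',z)
\]
continues analytically to $z>0$. As $z\to0$ it tends to
\[
\log\frac{|\sigma_M|_{M'}}{|\sigma_M|_M}-\log\frac{|\sigma_Y|_{Y'}}{|\sigma_Y|_Y}.
\]
\end{prop}

\begin{proof}
Over the neck $\frac14\le x\le\frac12$, the complex $M\oplus Y'$ contains two isometric
copies of the sum of all modes. Let
$\mathcal J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ act on the
index of the copy, and by zero on the channels. Let $f(r)$ increase from $0$ to
$\pi/2$ in the interior of the neck. Put
\[
B=f'(r)\,dr\wedge\mathcal J,\qquad d_\mu=d+\mu B .
\]
The unitary rotation $e^{f\mathcal J}$ transforms $d_1$ into $d$. At the outer end of
the neck it interchanges the two copies, up to sign. So it identifies
$(M\oplus Y',d_1)$ with $M'\oplus Y$.

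Let $K$ be the partial inverse of $d_N$, extended so as to anticommute with $dr\wedge$.
It is bounded on the neck, and $dK+Kd=1$ on the modes. Hence $[BK,d]=B$. Any product
containing two factors $B$ vanishes, so
\[
d_\mu=(1+\mu BK)\,d\,(1+\mu BK)^{-1}.
\]
Thus $d_\mu$ is equivalent to a compactly supported change of inner product, with
$v=BK+(BK)^*$.

This operator commutes with $e^{\mu f\mathcal J}$, which locally transforms $d_\mu$
into $d$. By finite propagation speed in $r$, we may compute $\theta_v(t)$ up to
$O(t^\infty)$ with a heat operator that is scalar in the index of the copy. Since
$\mathcal J$ is traceless, $\theta_v(t)=O(t^\infty)$. So Proposition \ref{var}(a)
applies.

The isomorphism $M\oplus Y'\to M'\oplus Y$ is the identity on the side $x>\frac12$ of
the neck. Classes in \eqref{hodge} of degree $k\le n/2$ have representatives supported
there, and those of degree $k>n/2$ are determined by their restrictions to it. So the
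isomorphism respects $\sigma_M$ and $\sigma_Y$.
\end{proof}

\subsection{Truncation of the Channels}

\begin{prop}\label{channels}
The function
\[
\log T(M',z)-\log T(M_\rho,z)-\log T(Y',z)+\log T(Y_\rho,z)
\]
is analytic for $z>0$. As $z\to0$ it equals
\[
\kappa\log z+\log\frac{|\sigma_M|_{M_\rho}}{|\sigma_M|_{M'}}
-\log\frac{|\sigma_Y|_{Y_\rho}}{|\sigma_Y|_{Y'}}+o(1).
\]
\end{prop}

\begin{proof}
For a $j$-form on $W_\rho$ let $\iota_j$ be the harmonic part of its component $\phi_j$
at $x=\rho$. It vanishes on exact forms. On the $b_j$-dimensional space of harmonic
$j$-forms on $N$ put
\[
G_j(z)=\iota_j(\Delta_{W_\rho}+z^2)^{-1}\iota_j^*,\qquad
X_j^W(z)=\log\det\bigl(G_j(z)+(\nu_j+\alpha_j)^{-1}\bigr).
\]
The scalar $(\nu_j+\alpha_j)^{-1}$ is the analogue of $G_j$ for the half-line $x<\rho$.

Compare the Laplacian of $W'$ with the direct sum of the absolute Laplacians of
$W_\rho$ and of the half-lines. They differ in finitely many boundary conditions. In
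degree $j$, the jump of $\phi_j$ is now required to vanish, and $\psi_{j-1}$ need no
longer vanish at $x=\rho$.

The solution $u=(\Delta+z^2)^{-1}\iota_j^*e$ is coclosed. So $du$ is the solution in
degree $j+1$ with normal boundary value $\pm e$, and $d^*du=-z^2u$. Consequently the
Weyl function in degree $j$ is block diagonal, with blocks
\[
G_j+(\nu_j+\alpha_j)^{-1},\qquad z^2\bigl(G_{j-1}+(\nu_{j-1}+\alpha_{j-1})^{-1}\bigr).
\]
By Krein's formula, the trace of the difference of the resolvents is the
$z^2$-derivative of the logarithm of its determinant. On subtracting the result for
$Y$ from that for $M$, the half-lines cancel. We find that the function in the
proposition equals
\begin{equation}\label{krein}
\frac12\sum_j(-1)^j\bigl(X_j^M(z)-X_j^Y(z)\bigr).
\end{equation}
There is no constant of integration: $M$ and $Y$ agree near $x=\rho$, so both sides tend
to zero as $z\to\infty$.

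Let $P$ now be the harmonic projection of $W_\rho$. Then
$G_j=z^{-2}\iota_jP\iota_j^*+G_j^0+O(z^2)$. The range of $\iota_jP\iota_j^*$ is the
image $L_j$ of $H^j(W)$ in $H^j(N)$. Let $p_j$ be the determinant of
$\iota_jP\iota_j^*$ on $L_j$. We have $X_j^W=\kappa\log z+X_j^0+o(1)$, and we compare
$X_j^0$ with the change of norms.

For $j>n/2$,
\[
X_j^0=\log\det(\iota_jP\iota_j^*+2|\alpha_j|).
\]
A harmonic form $\omega$ on $W_\rho$ defines a class on $W'$ of squared norm
$\|\omega\|^2+|\iota_j\omega|^2/2|\alpha_j|$. So the Gram determinant of $H^j(W)$ is
multiplied by $e^{X_j^0}(2|\alpha_j|)^{-b_j}$.

For $j\le n/2$, a closed $L^2$-form on $W'$ has $\iota_j\omega=0$. Conversely, a harmonic
form on $W_\rho$ with $\iota_j\omega=0$ extends by zero. So the norm on the kernel of
$H^j(W)\to H^j(N)$ does not change. Passing to the boundary norm on $L_j$ multiplies the
Gram determinant by $p_j$. For $j=n/2$ we have $X_j^0=\log p_j$.

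For $j<n/2$,
\[
X_j^0=\log p_j+\log\det C_j,
\]
where $C_j$ is the compression of $G_j^0+(2\alpha_j)^{-1}$ to $L_j^\perp$. For
$e\in L_j^\perp$, minimizing first over the half-line gives
\[
\|\partial_je\|^2=\inf_\omega\bigl(\|d\omega\|^2_{W_\rho}
+2\alpha_j|e-\iota_j\omega|^2\bigr)=\langle C_j^{-1}e,e\rangle .
\]
Thus $|\det\partial_j|^2=(\det C_j)^{-1}$.

Here we have measured boundary classes by $\iota_j$. This differs from the norm of $h$ by
the factor $\rho^{-\alpha_j}$, which enters on both $L_j$ and $L_j^\perp$ and so
contributes only a power $\rho^{\pm\alpha_jb_j}$. Altogether,
\[
\frac12\sum_j(-1)^jX_j^0+\log\frac{|\sigma_W|_{W'}}{|\sigma_W|_{W_\rho}}
=\sum_jb_j\kappa_j ,
\]
where $\kappa_j$ depends only on $n$ and $j$. The right side is the same for $M$ and $Y$,
and \eqref{krein} gives the result.
\end{proof}

\subsection{Proof of the Comparison Theorem}

We use the following result \cite{Lue,BM1,BM2}. On a compact odd-dimensional manifold with
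absolute boundary conditions, $\log(\|\cdot\|^{RS}/\|\cdot\|^R)$ is $\rk(E)$ times the
integral over the boundary of a universal polynomial in its curvature and second
fundamental form. For $M_\rho$ and $Y_\rho$ the second fundamental form is $\pm1$ times
the induced metric, so this term lies in $\cL$. Moreover, the analytic torsion of the
even-dimensional manifold $N$ is trivial. By \cite{Che,Mue}, the Reidemeister metric on
$\det H^*(Y_\rho)=\det H^*(N)$ is therefore the $L^2$-norm $|\cdot|_N$.

\begin{proof}[Proof of Theorem \ref{main2}]
Add Propositions \ref{modes} and \ref{channels}. We find that $\log T(M,z)-\log T(Y,z)$
continues to $z>0$, and that its constant term at $z=0$ is
\[
\log\frac{\|\sigma_M\|^{RS}_{M_\rho}}{|\sigma_M|_M}
-\log\frac{\|\sigma_Y\|^{RS}_{Y_\rho}}{|\sigma_Y|_Y}
\equiv\log\tau(M,E;g_0)+\log\frac{|\sigma_Y|_Y}{|\sigma_Y|_N}.
\]
By Theorem \ref{main1}, $\log T(Y,z)$ therefore continues to $z>0$ as well and has a
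constant term. By Proposition \ref{modelprop} and Remark \ref{closure}, this term is
congruent to $J_0$.

By Lemma \ref{nokernel}, the $L^2$-harmonic forms on $Y$ are the pull-backs of harmonic
forms on $N$ of degree $j>n/2$. Pull-back multiplies their squared norms by $(2j-n)^{-1}$.
Hence
\[
\log\frac{|\sigma_Y|_Y}{|\sigma_Y|_N}=\frac12\sum_{j>n/2}(-1)^jb_j\log(2j-n),
\]
which cancels the Betti numbers in $J_0$. Thus
$\log T(M,E;g_0)\equiv\log\tau(M,E;g_0)-\log T_{1/2}$. By Corollary \ref{reduction}, for a
general metric
\begin{equation}\label{almost}
\log\frac{\|\cdot\|^{RS}}{\|\cdot\|^R}+\log T_{1/2}(N,E;h)
=\sum_{w=0}^n\rk(E)\int_N\mathcal P_w\,d\mathrm{vol}_h ,
\end{equation}
with universal local invariants $\mathcal P_w$ of weight $w$.

Finally replace $x$ by $\lambda x$, keeping $g$ fixed. This replaces $h$ by $\lambda^2h$ and
multiplies the term of weight $w$ by $\lambda^{n-w}$. The left side of \eqref{almost}
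changes by a multiple of $\log\lambda$. Indeed, $\Str(x^s\cN e^{-t\Delta})$ has a simple
pole at $s=0$, while $T_{1/2}$ and $|\cdot|$ change by powers of $\lambda$. Hence the terms
with $w<n$ vanish.
\end{proof}

\section{Hyperbolic Three-Manifolds}\label{three}

\begin{proof}[Proof of Theorem \ref{main3}]
Write the heat kernel of $M$ as a sum over $\Gamma$. On $\mathbb H^3$ the pointwise traces
on functions and on $1$-forms are
\[
(4\pi t)^{-3/2}e^{-t},\qquad(4\pi t)^{-3/2}(e^{-t}+2+4t).
\]
The identity element therefore contributes $\rk(E)\Vol_R\cdot\,p(z)$ to $\log T(M,z)$, where
\[
p(z)=\frac{z^3-(1+z^2)^{3/2}}{6\pi}-\frac z{2\pi}.
\]
The sum over the other elements is integrable over $M$. It unfolds to the usual orbital
integrals, which do not depend on cocompactness and are computed in \cite{Fri}. For $z\gg0$
we obtain
\begin{equation}\label{selberg}
T(M,z)=e^{\rk(E)\Vol_R\cdot\,p(z)}\,Z_0\bigl(1+\sqrt{1+z^2}\bigr)\,Z_1(1+z)^{-1/2}.
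\end{equation}

The product $Z_0(s)$ converges for $s\ge2$, since the critical exponent of $\Gamma$ is less
than $2$. Also $\dim\cH^1=\dim\cH^2=b$ and $\cH^0=\cH^3=0$. By Theorem \ref{main1}, $Z_1$
continues along $s>1$, the limit $Z_1^*(1)$ exists and is positive, and
\[
T(M,E;g)^2=e^{-\rk(E)\Vol_R/3\pi}\,Z_0(2)^2/Z_1^*(1).
\]

The local invariants of weight two are spanned by the Gauss curvature $K$ of $h$,
$\operatorname{tr}h^{(2)}$, $|h^{(1)}|^2$ and $(\operatorname{tr}h^{(1)})^2$. For a hyperbolic
metric, $h^{(1)}=0$ and $\operatorname{tr}h^{(2)}=-K$. So Theorem \ref{main2} becomes
\[
T(M,E;g)^2\det\Delta_{N,E}=C^{\rk(E)\chi(N)}\tau(M,E;g)^2
\]
with a universal constant $C>0$.

To find $C$, take $M=\mathbb H^3$ with the trivial line bundle and $h_x=(1-x^2/4)^2h$, where
$h$ is the unit round metric. Then
\[
\Vol_R=-2\pi\log2,\qquad\tau^2=4\pi,\qquad\det\Delta_{S^2}=e^{1/2-4\zeta'(-1)}.
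\]
Hence $C^2=2^{2/3}e^{1/2-4\zeta'(-1)}/4\pi$.
\end{proof}

\begin{remark}
Let $\Gamma$ be a Schottky group with critical exponent less than $1$, and let $E$ be the
trivial line bundle. Then $\cH^*=0$ and
$\tau^2=\operatorname{Area}(N)\det\operatorname{Im}\Omega$, where $\Omega$ is the period matrix
for a marking whose $a$-cycles bound in $\oM$. Theorem \ref{main3} reads
\[
\frac{\det\Delta_N}{\operatorname{Area}(N)\det\operatorname{Im}\Omega}
=C^{\chi(N)}e^{\Vol_R/3\pi}\,\Bigl|\prod_{[\gamma]}\prod_{j\ge1}(1-q_\gamma^j)\Bigr|^2 .
\]
This is Zograf's formula \cite{MT}, written in terms of the renormalized volume. Theorem
\ref{main3} extends it to all torsion-free convex cocompact Kleinian groups of infinite
covolume and to all unitary twists, with the Reidemeister torsion in place of the period
matrix.
\end{remark}

\end{document}
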